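\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Corollary C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

\title[Noncommutative bilinear Hilbert transforms]{Noncommutative bilinear Hilbert transforms \\ and free orbits in the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the bilinear Hilbert transform of functions with values in noncommutative $L_p$ spaces. Given exponents with $1/p_1+1/p_2+1/p_3=1$, we prove that it maps $L_{p_1}\times L_{p_2}$ into $L_{p_3'}$ over every semifinite von Neumann algebra when all three exponents exceed $2$. The bound is uniform over all pairs of directions in all dimensions. Unlike in the scalar case, the inequality is false for Schatten classes as soon as one exponent is below $4/3$. The obstruction is a twisted Meyer inequality, which we disprove using an action of a free group on the line.
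\end{abstract}

\maketitle

\addtolength{\parskip}{+1ex}

\section*{Introduction}

Given two functions on the real line, their bilinear Hilbert transform is
$$\B(f,g)(x) \,=\, \mathrm{p.v.}\int_\R f(x+t)\,g(x-t)\,\frac{dt}{t}.$$
Call $(p_1,p_2,p_3)$ a \emph{H\"older triple} if $1<p_j<\infty$ and $\sum_j 1/p_j=1$. Lacey and Thiele proved that $\B:L_{p_1}\times L_{p_2}\to L_{p_3'}$, first in the \emph{local $L_2$ range} $p_1,p_2,p_3>2$ \cite{LT1} and then in a range which contains all H\"older triples \cite{LT2}. The definition of $\B$ only requires a product. It makes sense when $f$ and $g$ take values in the $L_p$ spaces of a semifinite von Neumann algebra $(\M,\tau)$, for instance in the Schatten classes $S_p$. This raises two questions.
\begin{itemize}
\item[Q1)] Is there a H\"older triple for which, over every $\M$,
$$\B: L_{p_1}(\R;L_{p_1}(\M))\times L_{p_2}(\R;L_{p_2}(\M))\to L_{p_3'}(\R;L_{p_3'}(\M))\,?$$
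\item[Q2)] Does this hold for all H\"older triples?
\end{itemize}

For operators without modulation invariance both answers are affirmative. This is due to Potapov/Skripka/Sukochev \cite{PSS} for divided differences and to Di~Plinio/Li/Martikainen/Vuorinen \cite{DLMV1} for multilinear Calder\'on-Zygmund operators. The closest results on $\B$ are those of Amenta/Uraltsev \cite{AU} and \cite{DLMV2}, which follow a Walsh model of Hyt\"onen/Lacey/Parissis \cite{HLP}. They apply to three spaces $[X_j,H_j]_{2/q_j}$, with $X_j$ UMD and $H_j$ Hilbert, provided that $\sum_j1/q_j>1$. For $S_{p_j}$, cotype forces $q_j\ge p_j$, so this condition excludes every H\"older triple. Our first result answers Q1 in the whole range of \cite{LT1}.

\begin{TheoA}
Let $(p_1,p_2,p_3)$ be a H\"older triple with $p_1,p_2,p_3>2$. Given a semifinite von Neumann algebra $\M$, vectors $u_1,u_2\in\R^d$ and $0<r<R<\infty$,
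$$\Big\|\int_{r<|t|<R}f(\cdot+tu_1)\,g(\cdot+tu_2)\,\frac{dt}{t}\Big\|_{p_3'}\,\le\, C\,\|f\|_{p_1}\|g\|_{p_2}.$$
The norms are those of $L_p(\R^d;L_p(\M))$, and $C$ depends only on the exponents.
\end{TheoA}

The answer to Q2 is negative.

\begin{TheoB}
If $(p_1,p_2,p_3)$ is a H\"older triple with $\min_jp_j<4/3$, then $\B$ is not bounded from $L_{p_1}(\R;S_{p_1})\times L_{p_2}(\R;S_{p_2})$ to $L_{p_3'}(\R;S_{p_3'})$.
\end{TheoB}

We do not decide the triples with $4/3\le\min_jp_j\le2$.

Our starting point is an idea of Parcet and Rogers \cite{PR}. A single Hilbert transform, placed in a crossed product or a matrix algebra, becomes a family of half-space cuts which change from row to row. Its boundedness then forces a twisted form of the inequality of Meyer used in \cite{Fef}, and this can be disproved along a rich enough orbit, after amplifying the group by a copy of $\Z$. See also \cite{PST} for a Meyer lemma for Schur multipliers. In \cite{PR} the cuts are rotated by an orthogonal action and the contradiction comes from Kakeya sets. Here the cuts are points of the line, moved by a free group of homeomorphisms. The boundedness of $\B$ would allow us to change signs at $K$ cuts in each row of a matrix, following typical sign patterns, at the cost $K^{1/2}$. We show that along a suitable free orbit the cost is at least $K^{1-2/p_3'}$. The orbit is carried over to finite matrices by Ramsey's theorem.

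The freedom to move the cuts also explains the form of Theorem A. Once matrix coefficients are allowed, the frequencies $x_i,y_j,z_k$ below are arbitrary, and collinear directions are no longer special.

\begin{TheoC}
Let $(p_1,p_2,p_3)$ be a H\"older triple.
\begin{itemize}
\item[a)] If $\min_jp_j>2$, then for all finite matrices $a,b$ and all reals $x_i,y_j,z_k$
$$\Big\|\Big(\sum\nolimits_j\sgn(x_i+y_j+z_k)\,a_{ij}b_{jk}\Big)_{ik}\Big\|_{p_3'}\le C\|a\|_{p_1}\|b\|_{p_2}.$$
If $\min_jp_j<4/3$, there is no such constant.
\item[b)] If $\min_jp_j>2$ and $\alpha,\beta$ are commuting, continuous, trace preserving flows on $\M$, then
$$\sup_{0<r<R}\Big\|\int_{r<|t|<R}\alpha_t(f)\,\beta_t(g)\,\frac{dt}t\Big\|_{p_3'}\le C\|f\|_{p_1}\|g\|_{p_2}.$$
\end{itemize}
\end{TheoC}

For scalar functions, Theorem A contains the uniform bounds of Grafakos/Li \cite{GL} and the local $L_2$ bounds for the triangular Hilbert transform studied in \cite{DT,KTZ}. We prove it in the triangular form, by the heat flow of two energies. Gaussian telescoping for entangled forms appears in \cite{DKST}, with a quartic energy. The idea of using instead a nonpolynomial trace function of a Gram matrix, whose Hessian decreases with the base point, is not ours. We recall it from work of OpenAI \cite{OAI} on the scalar triangular transform at the point $(3,3,3)$. We could not consult that text, we use no statement from it, and we claim no priority in the scalar case. The ingredient which takes us to the whole local $L_2$ range is Lemma \ref{L3}, an estimate near the vertex $(\infty,2,2)$.

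\section{Two square function estimates}\label{S1}

In this section the trace $\tau$ is finite, but no constant depends on $\tau(1)$.

\subsection{Gaussian weights and energies}

Fix disjoint bounded intervals $I_1,\dots,I_N$ of positive length. A \emph{step kernel} is a function $F=\sum_{i,k}F_{ik}\chi_{I_i\times I_k}$ with $F_{ik}\in\M$. We write $\|F\|_{L_p}$ for its norm in $L_p(\R^2;L_p(\M))$. We also regard $F$ as a matrix in $M_N(\M)$. In this algebra $\Tr$ is the unnormalized trace, $\|\cdot\|_2$ its Hilbert norm and $\|\cdot\|$ the operator norm.

Let $g_s$ be the centered Gaussian density of variance $s$, and set
$$W(s,\omega)=\operatorname{diag}\Big(\int_{I_i}g_s(x-\omega)\,dx\Big).$$
With primes for derivatives in $\omega$, we have $\partial_sW=\frac12W''$ and
\begin{equation}\label{Wcomp}
W(s,\omega)\le\sqrt2\,W(2s,\omega),\qquad |W'(s,\omega)|\lesssim s^{-1/2}\,W(2s,\omega).
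\end{equation}
Given $\omega\in\R^3$, put $W_1=W(2s,\omega_1)$, $W_2=W(s,\omega_2)$ and $W_3=W(2s,\omega_3)$. To a pair of step kernels $F,G$ we associate
$$A=W_1^{\frac12}FW_2^{\frac12},\qquad B=W_2^{\frac12}GW_3^{\frac12},\qquad \ell=W_2'W_2^{-1},$$
$$a=A^*A,\qquad b=BB^*,\qquad \dot a=\partial_{\omega_1}a,\qquad \dot b=\partial_{\omega_3}b.$$
Let $\Pi$ be the plane $\omega_1+\omega_2+\omega_3=0$ with the measure $d\omega_1d\omega_2$. Fix $0<s_0<s_1$ and write $\iint$ for $\int_{s_0}^{s_1}\int_\Pi\,d\omega\,ds$. The entries of $W$ add up to at most $1$, and the $i$-th one has integral $|I_i|$ in $\omega$. Hence
$$\|A\|\le\|F\|_{L_\infty},\qquad\int_\Pi\Tr a=\|F\|_{L_2}^2,$$
and likewise for $B$, $b$ and $G$.

An \emph{energy} is a smooth function $e\ge0$ of $(a,b)$ which vanishes at $(0,0)$. We view it as a function of the three weights, and hence of $(s,\omega)$. Set
$$J_j=\frac{d^2}{d\lambda^2}\Big|_{\lambda=0}e(\dots,W_j+\lambda W_j',\dots),\qquad J_{13}=\partial_{\omega_1}\partial_{\omega_3}e.$$

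\begin{lemma}\label{L1}
Every energy satisfies
$$\iint\Big(J_1+\frac12J_2+J_3\Big)\,\le\,\int_\Pi e\,\big|_{s=s_0}+\frac52\iint|J_{13}|.$$
\end{lemma}

\dem Any two of the $\omega_j$ are coordinates on $\Pi$, and the logarithmic derivatives of the weights grow polynomially. Thus $a$, $b$, $e$ and their derivatives have Gaussian decay on $\Pi$, uniformly in $s_0\le s\le s_1$. The heat equation and the chain rule give
$$\partial_se=(\partial_{\omega_1}^2e-J_1)+\tfrac12(\partial_{\omega_2}^2e-J_2)+(\partial_{\omega_3}^2e-J_3).$$
Each $\partial_{\omega_i}-\partial_{\omega_j}$ is tangent to $\Pi$, so $\int_\Pi\partial^2_{\omega_j}e=\int_\Pi J_{13}$ for every $j$. Integrate, and discard the nonnegative boundary term at $s_1$. \fin

\subsection{A logarithmic energy}

For $x\ge0$ write $R_x=(1+x)^{-1}$ and $U_x=1-R_x$. Then $R_x$ decreases and $U_x$ increases with $x$. We will also use that, for $h$ self-adjoint, $\Tr(xhyh)$ is increasing in each of $x,y\ge0$.

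\begin{lemma}\label{L2}
We have
\begin{equation}\label{pure}
\iint\Big[\Tr(R_a\dot aR_a\dot a)+\frac12\Tr(U_a\ell U_a\ell)\Big]\le\|F\|_{L_2}^2,
\end{equation}
and the same holds for $b$ and $G$. Moreover,
\begin{equation}\label{mixed}
\iint\big\|(1+AA^*)^{-\frac12}A\ell B(1+B^*B)^{-\frac12}\big\|_2^2\,\lesssim\,\|F\|_{L_2}^2+\|G\|_{L_2}^2.
\end{equation}
\end{lemma}

\dem Let $\phi(t)=t-\log(1+t)$ and $e=\Tr\phi(a+b)$, so that $0\le e\le\Tr(a+b)$. The Hessian of $\Tr\phi$ at $x$ is $(h,h')\mapsto\Tr(R_xhR_xh')$. Since $a+b$ is linear in the pair $(W_1,W_3)$, with $R=R_{a+b}$ we get
$$J_1=\Tr(R\dot aR\dot a),\qquad J_3=\Tr(R\dot bR\dot b),\qquad J_{13}=\Tr(R\dot aR\dot b).$$
Let $X$ be the column with entries $A$ and $B^*$. Then $X^*X=a+b$ and $e=\Tr\phi(XX^*)$. The matrix $XX^*$ is linear in $W_2$, with derivative $X\ell X^*$ in the direction $W_2'$. As $X^*R_{XX^*}X=U_{a+b}$, we find
$$J_2=\Tr(U_{a+b}\ell U_{a+b}\ell).$$
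If $G=0$ then $J_{13}=0$, and Lemma \ref{L1} gives \eqref{pure}. Taking $F=0$ gives its analog for $b$. In general,
$$2|J_{13}|\le J_1+J_3\le\Tr(R_a\dot aR_a\dot a)+\Tr(R_b\dot bR_b\dot b).$$
Lemma \ref{L1} and \eqref{pure} now bound $\iint J_2$ by the right side of \eqref{mixed}. Finally, $J_2\ge\Tr(U_a\ell U_b\ell)$, which is the integrand in \eqref{mixed}. \fin

\subsection{A Carleson embedding energy}

When both kernels are bounded, only the smaller $L_2$ norm matters, up to an arbitrarily small power. The energy we use is modeled on the Bellman function of the Carleson embedding theorem; see \cite{CT} for its matrix form.

\begin{lemma}\label{L3}
Assume that $\|F\|_{L_\infty},\|G\|_{L_\infty}\le1$, $\|F\|_{L_2}^2\le E$ and $\|G\|_{L_2}^2\le E'$, where $E,E'>0$. Then, for every $\varepsilon>0$,
$$\iint\|A\ell B\|_2^2\,\lesssim_\varepsilon\,\min(E,E')^{1-\varepsilon}\max(E,E')^{\varepsilon}.$$
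\end{lemma}

\dem Replacing $(F,G)$ by the adjoint matrices $(G^*,F^*)$ and exchanging $\omega_1,\omega_3$ if necessary, we may assume $\rho=E/E'\ge1$. We first show that, if in addition $\|F\|_{L_\infty}^2\le\frac12$, then
\begin{equation}\label{res}
\iint\big\|A\ell(1-a)^{-1}B\big\|_2^2\,\lesssim\,E'(1+\log\rho).
\end{equation}
Let $S=(1-a)^{-1}$, so $1\le S\le2$, and take $e=\Tr(B^*SB)\le2\Tr b$. Then
$$J_1=2\|S^{\frac12}\dot aSB\|_2^2,\qquad J_3=0,\qquad J_{13}=\Tr(\dot b\,S\dot aS).$$
To compute $J_2$, write $e=\Tr(B^*B)+\Tr(X^*(1-Y)^{-1}X)$ with $X=AB$ and $Y=AA^*$. The matrices $B^*B$, $X$ and $Y$ are linear in $W_2$. The last two have derivatives $X'=A\ell B$ and $Y'=A\ell A^*$. Therefore
$$J_2=2\big\|(1-Y)^{-\frac12}\big(X'+Y'(1-Y)^{-1}X\big)\big\|_2^2\ge2\|A\ell SB\|_2^2.$$
It remains to control $J_{13}$. Put $\eta=1/\rho$ and $Z=S\dot aS$. For $t,t'\ge0$ we have
$$\frac1{t+t'+2\eta}\le\int_\eta^\infty\frac{du}{(u+t)(u+t')}.$$
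Apply this to the commuting operators of left and right multiplication by $b$. By the Cauchy-Schwarz inequality,
$$|J_{13}|^2\le\big(2\|ZB\|_2^2+2\eta\|Z\|_2^2\big)\int_\eta^\infty\Theta(u)\,du,$$
where $\Theta(u)=\Tr\big((u+b)^{-1}\dot b\,(u+b)^{-1}\dot b\big)$. Hence
$$\frac52|J_{13}|\le\|\dot aSB\|_2^2+4\eta\|\dot a\|_2^2+C\int_\eta^\infty\Theta(u)\,du.$$
The first term is at most $J_1$. By \eqref{pure} and $a\le1$, the integral $\iint$ of the second is $\lesssim\eta E=E'$. Applying \eqref{pure} to $u^{-1/2}G$ gives $\iint\Theta(u)\le E'/u$. Also $\Theta(u)\le4u^{-2}\Theta(1)$, because $b\le1$. We use the former bound for $u\le1$ and the latter for $u\ge1$. The third term then contributes $\lesssim E'(1+\log\rho)$, and Lemma \ref{L1} yields \eqref{res}.

We now remove the resolvent. Fix $m\ge1$. Since $\sum_k(-1)^k\binom mkk^i=0$ for $0\le i<m$, there is a bounded function $h$ on $[0,\frac1{2m}]$ such that
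$$\sum_{k=0}^m(-1)^k\binom mk\frac1{1-kx}=x^mh(x).$$
Take $x=\zeta a$ with $\zeta=\frac1{2m}\rho^{-1/2m}$. This gives
$$A\ell B=\sum_{k=1}^m(-1)^{k+1}\binom mkA\ell(1-k\zeta a)^{-1}B+\zeta^m(A\ell A^*)\,Aa^{m-1}h(\zeta a)B.$$
We apply \eqref{res} to $(k\zeta)^{1/2}F$ in each term of the sum. For the remainder we use $\|A\ell A^*\|_2^2\le4\Tr(U_a\ell U_a\ell)$ and \eqref{pure}. Altogether,
$$\iint\|A\ell B\|_2^2\lesssim_m\zeta^{-1}E'(1+\log\rho)+\zeta^{2m}E\lesssim_mE'\rho^{1/m}.$$
It suffices to choose $m\ge1/\varepsilon$. \fin

\section{The local $L_2$ range}

In this section we prove Theorem A. Given $\psi\in L_1(\R)$, consider the form
$$\Lambda_\psi(F_1,F_2,F_3)=\int_{\R^3}\tau\big(F_1(x_1,x_2)F_2(x_2,x_3)F_3(x_3,x_1)\big)\,\psi(x_1+x_2+x_3)\,dx.$$
H\"older's inequality on the planes $x_1+x_2+x_3=t$ gives
\begin{equation}\label{triv}
|\Lambda_\psi(F_1,F_2,F_3)|\le\|\psi\|_1\prod\nolimits_j\|F_j\|_{L_{p_j}}
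\end{equation}
whenever $1\le p_j\le\infty$ and $\sum_j1/p_j=1$. We write $\Lambda$ for the form with $\psi(t)=t^{-1}\chi_{r<|t|<R}$. The constants below do not depend on $r$ and $R$.

\subsection{A restricted type estimate}

\begin{lemma}\label{L4}
Let $F_1,F_2,F_3$ be step kernels with $\|F_j\|_{L_\infty}\le1$ and $\|F_j\|_{L_2}^2\le E_j$, where $E_j>0$. If $\rho=E_{\max}/E_{\min}$ and $\varepsilon>0$, then
$$|\Lambda(F_1,F_2,F_3)|\,\lesssim_\varepsilon\,\rho^\varepsilon\Big(\frac{E_1E_2E_3}{E_{\max}}\Big)^{\frac12}.$$
\end{lemma}

\dem Take $s_0=r^2$ and $s_1=R^2$. A change of variables gives
$$\psi(t):=-\int_{s_0}^{s_1}g_{3s}'''(t)\sqrt s\,ds=\frac2t\big(g_3''(t/R)-g_3''(t/r)\big).$$
This differs from $2g_3''(0)\,t^{-1}\chi_{r<|t|<R}$ by a function of $L_1$ norm $O(1)$, and $g_3''(0)\neq0$. By \eqref{triv} with exponents $\infty,2,2$ in a suitable order, it suffices to estimate $\Lambda_\psi$. With indices modulo $3$, set
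$$X_j=W(2s,\omega_j)^{\frac12}F_jW(2s,\omega_{j+1})^{\frac12},\qquad d_j=W'(s,\omega_j)W(2s,\omega_j)^{-1}.$$
Since $g_s'*g_s'*g_s'=g_{3s}'''$, we have
$$\Lambda_\psi(F_1,F_2,F_3)=\iint\sqrt s\,\Tr(X_1d_2X_2d_3X_3d_1).$$
Note that $\sqrt s\,\|d_j\|\lesssim1$ by \eqref{Wcomp}.

For $k\in\Z$ let $\lambda_{j,k}=2^kE_j^{1/2}$ and $X_{j,k}=X_j\chi_{[0,\lambda_{j,k}]}(|X_j|)$. We claim that
\begin{equation}\label{H}
H_{j,k}:=\iint\|X_{j,k}d_{j+1}X_{j+1,k}\|_2^2\lesssim_\varepsilon\rho^\varepsilon E_jE_{j+1}\min\big(4^k,E_j^{-1},E_{j+1}^{-1}\big).
\end{equation}
Use the notation of Section \ref{S1} for $(F,G)=(F_j,F_{j+1})$ and the centers $(\omega_j,\omega_{j+1},\omega_{j+2})$. Put $\lambda=\lambda_{j,k}$ and $\mu=\lambda_{j+1,k}$. Then
$$X_{j,k}d_{j+1}X_{j+1,k}=P\,A\ell B\,P',$$
where $P=\chi_{[0,\lambda]}(|X_j^*|)$ and $P'=\chi_{[0,\mu]}(|X_{j+1}|)$. Lemma \ref{L3} gives the last two bounds in \eqref{H}. By \eqref{Wcomp} we have $AA^*\le\sqrt2X_jX_j^*$, so $\|P(\lambda^2+AA^*)^{1/2}\|\le2\lambda$. Similarly $\|(\mu^2+B^*B)^{1/2}P'\|\le2\mu$. Applying \eqref{mixed} to $F/\lambda$ and $G/\mu$, we obtain
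$$H_{j,k}\lesssim\lambda^2\mu^2\big(E_j\lambda^{-2}+E_{j+1}\mu^{-2}\big)=2\cdot4^kE_jE_{j+1}.$$
This proves the claim.

Now let $T_k=\Tr(X_{1,k}d_2X_{2,k}d_3X_{3,k}d_1)$. It tends to $0$ as $k\to-\infty$. It equals the full trace once $2^k\ge E_{\min}^{-1/2}$, because $\|X_j\|\le1$. The difference $T_k-T_{k-1}$ is a sum over $j=1,2,3$ of terms
$$\Tr\big(\Delta\,d_{j+1}X_{j+1,k'}\,d_{j+2}\,X_{j+2,k''}d_j\big),\qquad\Delta=X_{j,k}-X_{j,k-1},$$
with $k',k''\in\{k-1,k\}$. On its support, $|\Delta|$ is at least $\lambda_{j,k}/2$. Thus $\Delta=\Delta N\Delta$ for some $N$ with $\|N\|\le2/\lambda_{j,k}$, and the term equals
$$\Tr\big(N\,(\Delta d_{j+1}X_{j+1,k'})\,d_{j+2}\,(X_{j+2,k''}d_j\Delta)\big).$$
The two products in parentheses are obtained from those defining $H_{j,k}$ and $H_{j+2,k}$ by multiplying on both sides by projections. By the Cauchy-Schwarz inequality and \eqref{H},
$$\iint\sqrt s\,|T_k-T_{k-1}|\lesssim\sum_j\frac{(H_{j,k}H_{j+2,k})^{\frac12}}{\lambda_{j,k}}\lesssim_\varepsilon\rho^\varepsilon(E_1E_2E_3)^{\frac12}\min\big(2^k,E_{\max}^{-\frac12}\big).$$
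Here we used that $E_{\max}$ appears in one of the two minima, and bounded the other one by $4^k$. Summing over $2^k<2E_{\min}^{-1/2}$ gives the assertion with an extra factor $1+\log\rho$. This is harmless, since $\varepsilon$ is arbitrary. \fin

\subsection{Interpolation and transference}

\begin{theorem}\label{Tri}
If $\M$ is semifinite and $(p_1,p_2,p_3)$ is a H\"older triple with all $p_j>2$, then
$$|\Lambda(F_1,F_2,F_3)|\le C\prod\nolimits_j\|F_j\|_{L_{p_j}}.$$
\end{theorem}

\dem By \eqref{triv} and density, we may assume that the $F_j$ are step kernels over a common family of intervals, with values in a corner of $\M$ of finite trace. Let $c_{j,i}$ be the generalized singular value of $F_j\in L_\infty(\R^2)\bar\otimes\M$ at the point $2^{i-1}$. The spectral projection of $|F_j|$ on $(c_{j,i+1},c_{j,i}]$, taken in that algebra, has trace at most $2^i$. Cutting by these projections gives $F_j=\sum_{i\in\Z}c_{j,i}F_{j,i}$ in $L_{p_j}$. The $F_{j,i}$ are step kernels and
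$$\|F_{j,i}\|_{L_\infty}\le1,\qquad\|F_{j,i}\|_{L_2}^2\le2^i,\qquad\sum\nolimits_i\big(2^{i/p_j}c_{j,i}\big)^{p_j}\lesssim\|F_j\|_{L_{p_j}}^{p_j}.$$
The numbers $\theta_j=\frac12-\frac1{p_j}$ are positive and add up to $\frac12$. Therefore
$$\frac{i_1+i_2+i_3-i_{\max}}2=\sum\nolimits_j\frac{i_j}{p_j}-\sum\nolimits_j\theta_j(i_{\max}-i_j).$$
Lemma \ref{L4} with $\varepsilon=\frac12\min_j\theta_j$ then yields
$$|\Lambda(F_1,F_2,F_3)|\lesssim\sum_{i_1,i_2,i_3}2^{-\varepsilon(i_{\max}-i_{\min})}\prod\nolimits_j2^{i_j/p_j}c_{j,i_j}.$$
Fix $i_2-i_1$ and $i_3-i_1$, apply H\"older's inequality in $i_1$, and sum over the two differences. \fin

\noindent{\bf End of the proof of Theorem A.} We prove Corollary C b) by Calder\'on's transference argument. Given $f_j\in L_{p_j}(\M)$, define on $[-L,L]^2$
\begin{align*}
F_1(x_1,x_2)&=\alpha_{x_1+x_2}\beta_{-x_1}f_1,\\
F_2(x_2,x_3)&=\alpha_{-x_3}\beta_{x_2+x_3}f_2,\\
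F_3(x_3,x_1)&=\alpha_{-x_3}\beta_{-x_1}f_3,
\end{align*}
and extend these kernels by zero. On $[-L,L]^3$ we have $\tau(F_1F_2F_3)=\tau(\alpha_t(f_1)\beta_t(f_2)f_3)$ with $t=x_1+x_2+x_3$. For $|t|<R$, the corresponding section of the cube has $dx_1dx_2$-measure $3L^2+O(RL)$. On the other hand, $\prod_j\|F_j\|_{L_{p_j}}=4L^2\prod_j\|f_j\|_{p_j}$. Apply Theorem \ref{Tri}, divide by $L^2$ and let $L\to\infty$. Duality gives Corollary C b). Theorem A is the case of the translation flows along $u_1$ and $u_2$ on $L_\infty(\R^d)\bar\otimes\M$. \fin

\section{Twisted cuts along free orbits}

In this section we prove Theorem B. We first derive a twisted Meyer inequality from the boundedness of $\B$. We then construct two operators over a free group which differ by a few changes of sign and a truncation, but have very different norms. Finally, we realize these operations by cuts in the rows of a finite matrix.

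\subsection{A twisted Meyer inequality}

\begin{lemma}\label{L5}
If $\B$ is bounded on Schatten class valued functions for the H\"older triple $(p_1,p_2,p_3)$, then
\begin{equation}\label{Schur}
\Big|\sum\nolimits_{i,j,k}\sgn(x_i+y_j+z_k)\,a_{ij}b_{jk}c_{ki}\Big|\le C\|a\|_{p_1}\|b\|_{p_2}\|c\|_{p_3}
\end{equation}
for all finite matrices $a,b,c$ and all reals $x_i,y_j,z_k$.
\end{lemma}

\dem By averaging over two small opposite shifts of the $x_i$, we may assume that no sum $x_i+y_j+z_k$ vanishes. Let $D_1,D_2,D_3$ be diagonal with entries $x_i$, $-y_j/2$ and $z_k$. Let $\phi\ge0$ be a nonzero Schwartz function with compact Fourier support. Consider the functions
$$\phi(t/L)\,e^{\mathrm itD_1}ae^{-\mathrm itD_2},\quad\phi(t/L)\,e^{\mathrm itD_2}be^{-\mathrm itD_3},\quad\phi(t/L)\,e^{\mathrm itD_3}ce^{-\mathrm itD_1},$$
and call them $f_1,f_2,f_3$. The symbol of $\B$ is $\mathrm i\pi\sgn(\xi-\eta)$. On the spectra of $(f_1)_{ij}$ and $(f_2)_{jk}$ we have $\xi-\eta=x_i+y_j+z_k+O(1/L)$. Thus, for large $L$, the integral $\int\operatorname{tr}(\B(f_1,f_2)f_3)$ is $\mathrm i\pi L\int\phi^3$ times the sum in \eqref{Schur}. The product of the norms of the $f_j$ is a constant times $L\|a\|_{p_1}\|b\|_{p_2}\|c\|_{p_3}$. \fin

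The validity of \eqref{Schur} is invariant under cyclic permutations of the exponents. It is therefore enough to disprove it when
$$q:=p_3'>4.$$

Let $\Omega$ be a finite set, and attach positive integers $t_1(\xi)<\dots<t_{K+1}(\xi)$ to each $\xi\in\Omega$. Let $V$ be a finite matrix with rows indexed by $(\xi,\epsilon)\in\Omega\times\{\pm1\}^K$, and attach a positive integer $h(\kappa)$ to each column $\kappa$. Define
$$(\mathcal TV)_{(\xi,\epsilon),\kappa}=\sum_{i=1}^K\epsilon_i\,\chi_{[t_i(\xi),t_{i+1}(\xi))}\big(h(\kappa)\big)\,V_{(\xi,\epsilon),\kappa}.$$

\begin{lemma}\label{L6}
If \eqref{Schur} holds and $\mathcal N=2^K|\Omega|$ is the number of rows, then
$$\|\mathcal TV\|_q\,\lesssim\,\sqrt K\,\mathcal N^{1/p_1}\|V\|_{p_2}.$$
\end{lemma}

\dem By duality and H\"older's inequality, \eqref{Schur} bounds the bilinear map with symbol $\chi_{x_i+y_j+z_k>0}$ from $S_{p_1}\times S_{p_2}$ to $S_q$, if no sum vanishes. Let $a$ be multiplication by $\epsilon_1+\dots+\epsilon_K$ on $\ell_2(\Omega\times\{\pm1\}^K)$. Khintchine's inequality gives $\|a\|_{p_1}\lesssim\sqrt K\mathcal N^{1/p_1}$.

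Consider the orthonormal basis $e_\xi\otimes w_S$, where $w_S$ is the normalized Walsh function of $S\subset\{1,\dots,K\}$. Give $e_\xi\otimes w_S$ the frequency $y=\sum_{i\in S}t_i(\xi)$. In this basis, the entries of multiplication by $\epsilon_i$ join frequencies with $|y-y'|=t_i(\xi)$. Moreover,
$$\chi_{|y-y'|\le h(\kappa)}=\chi_{y-y'+h(\kappa)+\frac12>0}-\chi_{y-y'-h(\kappa)-\frac12>0}.$$
Applied to $(a,V)$, the bilinear map with this symbol multiplies the entry $V_{(\xi,\epsilon),\kappa}$ by $\sum_i\epsilon_i\chi_{t_i(\xi)\le h(\kappa)}$. The resulting matrix thus satisfies the stated bound. Repeat the argument with $t_{i+1}$ in place of $t_i$ and subtract. \fin

\subsection{A product of free matrices}\label{Free}

Let $\F$ be the free group with generators $g_{i,\beta}$, where $1\le i\le n$ and $\beta\in\{0,1\}$. We write $\tau$ for the normalized trace on $\mathbb C[\F]$ and on $M_2(\mathbb C[\F])$. The amplification of $\F$ by $\Z$ appears through a variable $z=e^{\mathrm i\theta}$. Set
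$$C_z=\frac1{\sqrt2}\begin{pmatrix}1&z\\ z&-1\end{pmatrix},\qquad U_i=\begin{pmatrix}g_{i,0}&0\\0&g_{i,1}\end{pmatrix},$$
$$T(z)=U_nC_z\cdots U_1C_z,\qquad Z(z)=T(z)T(z)^*.$$
The product $T(z)$ is unitary for $z=\pm1$. For other values of $z$ its moments grow with $n$, as is usual for products of free variables \cite{Ka}.

\begin{lemma}\label{L7}
We have $\tau(Z(z))=1$, and
\begin{itemize}
\item[i)] $\tau\big(Z(e^{\mathrm i\theta})^m\big)\le\exp(2^mn\sin^2\theta)$ for every integer $m\ge1$,
\item[ii)] $\tau\big(Z(e^{\mathrm i\theta})Z(e^{\mathrm i\theta'})\big)\ge n/2$ whenever $|\theta-\frac\pi2|,|\theta'-\frac\pi2|\le\frac1{2\sqrt n}$.
\end{itemize}
\end{lemma}

\dem Let $Z_0=1$ and $Z_i(z)=U_iC_zZ_{i-1}(z)C_z^*U_i^*$, so that $Z=Z_n$. Suppose that $Y,Y'$ involve only generators of index less than $i$, and let $X=U_iYU_i^*$, $X'=U_iY'U_i^*$. Inspection of reduced words gives
\begin{equation}\label{free}
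\tau(X_{01})=0,\qquad\tau(X_{01}X'_{01})=0,\qquad\tau(X_{00}X'_{11})=\tau(Y_{00})\tau(Y'_{11}),
\end{equation}
and the same with $0$ and $1$ exchanged. The diagonal entries of $C_zC_z^*$ equal $1$. By induction, the matrix of traces of the entries of $Z_i(z)$ is the identity. With $\sigma=e_{01}-e_{10}$ we have
$$C_z^*C_{z'}=\frac{1+\bar zz'}2+\frac{z'-\bar z}2\,\sigma.$$

In particular, $\tau(Z_{i+1}^m)=\tau\big((Z_i(1+\mathrm i\sin\theta\,\sigma))^m\big)$. Expand the power. The terms with exactly one factor $\sigma$ vanish by the first identity in \eqref{free}. By H\"older's inequality, each term with more factors is at most $\sin^2\theta\,\tau(Z_i^m)$ in modulus. Hence $\tau(Z_{i+1}^m)\le(1+2^m\sin^2\theta)\tau(Z_i^m)$, which gives i).

For ii), let $\mu_i=\tau(Z_i(z)Z_i(z'))$ and $M=C_z^*C_{z'}$. Then $\mu_{i+1}=\tau(Z_i(z)MZ_i(z')M^*)$. The terms with one factor $\sigma$ vanish again, and \eqref{free} gives $\tau(Z_i(z)\sigma Z_i(z')\sigma^*)=1$. For $i=0$ all these facts are immediate. Therefore
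$$\mu_{i+1}=\cos^2\Big(\frac{\theta-\theta'}2\Big)\mu_i+\sin^2\Big(\frac{\theta+\theta'}2\Big)\ge\Big(1-\frac1{4n}\Big)\mu_i+\frac34.$$
As $(1-\frac1{4n})^n\ge\frac34$, we get $\mu_n\ge\frac9{16}n$. \fin

Fix an integer $m\ge\max(2,p_2/2)$. From now on constants may depend on the exponents and on $m$, but not on $n$. Let $N=2^{m+1}n$ and $L=\lfloor\sqrt n\rfloor$, and let $\mathcal I$ be the set of integers in $[N/2,N/2+L)$. With $c_k=2^{-N}\binom Nk$, put
$$P(z)=\sum_{k=0}^Nc_kz^{-2k},\qquad Q(z)=\sum_{k\in\mathcal I}(-1)^kc_kz^{-2k}.$$
Expand $P(z)T(z)=\sum_lV_lz^{-l}$ and $Q(z)T(z)=\sum_lY_lz^{-l}$, where $-n\le l\le2N$. Form the block rows $\mathbf V=(V_l)_l$ and $\mathbf Y=(Y_l)_l$.

\begin{lemma}\label{L8}
We have
$$\tau\big((\mathbf{VV}^*)^m\big)^{\frac1m}\lesssim n^{-\frac12},\qquad\tau(\mathbf{YY}^*)\lesssim n^{-\frac12},\qquad\tau\big((\mathbf{YY}^*)^2\big)\gtrsim1.$$
\end{lemma}

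\dem Parseval's identity gives $\mathbf{VV}^*=\int|P|^2Z\,\frac{d\theta}{2\pi}$ and $\mathbf{YY}^*=\int|Q|^2Z\,\frac{d\theta}{2\pi}$. Note that $|P|^2=\cos^{2N}\theta\le\exp(-N\sin^2\theta)$. By Minkowski's inequality and Lemma \ref{L7} i), the first quantity is at most $\int\exp(-2^mn\sin^2\theta)\frac{d\theta}{2\pi}\lesssim n^{-1/2}$.

For $k\in\mathcal I$ we have $c_k\sim n^{-1/2}$. The second quantity is $\sum_{k\in\mathcal I}c_k^2\lesssim n^{-1/2}$. If $|\theta-\frac\pi2|\le\frac1{2\sqrt n}$, the arguments of the terms of $Q$ lie in an interval of length $1$, so $|Q|\gtrsim1$. Since $\tau(Z(z)Z(z'))\ge0$ for all $z,z'$, the last estimate follows from Lemma \ref{L7} ii). \fin

Next we show that the index $k$ can be read from an orbit in the line. Given a word $b=(b_0,\dots,b_n)\in\{0,1\}^{n+1}$, let $\varphi(b)$ be the number of $i$ with $b_i\ne b_{i-1}$, and let $g_b=g_{n,b_n}\cdots g_{1,b_1}$. Multiplying out $T(z)$ gives
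\begin{equation}\label{expand}
V_l=\sum_{2k-\varphi(b)=l}c_k\,a_b\,e_{b_nb_0}\otimes g_b
\end{equation}
for certain $a_b=\pm2^{-n/2}$. The same formula gives $Y_l$, with $(-1)^k\chi_{\mathcal I}(k)c_k$ in place of $c_k$.

For $\beta\in\{0,1\}$, choose an increasing homeomorphism $\gamma_\beta$ of $\R$ which maps $[\nu-\frac54,\nu+\frac14]$ into $[\nu-\frac14,\nu+\frac14]$ for each integer $\nu\equiv\beta\bmod2$. Let $g_{i,\beta}$ act on $\R$ by $\gamma_\beta$. If $\nu\equiv b_0\bmod2$, induction along the word shows that $g_b\cdot\nu$ lies within $\frac14$ of $\nu+\varphi(b)$. The columns of $\mathbf V$ are indexed by pairs $(l,b_0)$. Let $\nu(l,b_0)$ be the element of $\{l,l+1\}$ with the parity of $b_0$. Then every term of \eqref{expand} satisfies
\begin{equation}\label{orbit}
g_b\cdot\nu(l,b_0)\in\mathcal J_k:=\big[2k-\tfrac14,2k+\tfrac54\big].
\end{equation}
The intervals $\mathcal J_k$ are pairwise disjoint.

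\subsection{From orbits to finite matrices}

The next lemma imitates the order of an orbit on a finite set. Its first step is the known link between Ramsey's theorem and amenability for groups of order preserving maps; see Pestov \cite{Pe} and Moore \cite{Mo}. Freeness allows us to treat each generator separately.

\begin{lemma}\label{L9}
Let a finitely generated free group $\Gamma$ act on $\R$ by increasing bijections. Let $\Sigma\subset\Gamma$ and $D\subset\R$ be finite, and let $\eta>0$. There are a finite $\Gamma$-set $\Xi$ and strictly increasing maps $H_\xi:D\cup\Sigma\cdot D\to\{1,2,\dots\}$, $\xi\in\Xi$, such that
\begin{itemize}
\item[i)] no element of $\Sigma\setminus\{e\}$ fixes a point of $\Xi$,
\item[ii)] for all but at most $\eta|\Xi|$ points $\xi$, we have $H_{g^{-1}\xi}(t)=H_\xi(g\cdot t)$ for every $g\in\Sigma$ and $t\in D$.
\end{itemize}
\end{lemma}

\dem Let $s_1,\dots,s_M$ be free generators. We may assume that $\Sigma$ is a ball for the word length. Put $D'=\Sigma\cdot D$ and $D_i=D'\cap s_i^{-1}D'$. If $H:D'\to\{1,2,\dots\}$ is strictly increasing, the restrictions of $H$ and $H\circ s_i$ to $D_i$ both belong to the set $\mathcal X_i$ of increasing $|D_i|$-tuples of positive integers. Define
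$$\Phi(H)=\big(\delta_{H|_{D_i}}-\delta_{H\circ s_i|_{D_i}}\big)_i\in\bigoplus\nolimits_i\ell_1(\mathcal X_i).$$
We claim that $0$ lies in the closed convex hull of the $\Phi(H)$. Otherwise, the Hahn-Banach theorem gives bounded real functions $\psi_i$ on $\mathcal X_i$ with
$$\sum\nolimits_i\big[\psi_i(H|_{D_i})-\psi_i(H\circ s_i|_{D_i})\big]\ge1\quad\mbox{for all }H.$$
By Ramsey's theorem there is an infinite set of integers on whose tuples each $\psi_i$ oscillates by less than $1/M$. Any $H$ with values in that set gives a contradiction.

Given $\eta'>0$, we may thus find a finite list $(H_\xi)_{\xi\in\Xi}$, possibly with repetitions, such that $\|\sum_\xi\Phi(H_\xi)\|_1\le\eta'|\Xi|$. For each $i$, the lists $(H_\xi|_{D_i})_\xi$ and $(H_\xi\circ s_i|_{D_i})_\xi$ then agree up to order, apart from at most $\eta'|\Xi|$ entries. So we can let $s_i$ act on $\Xi$ by a permutation such that
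$$H_{s_i^{-1}\xi}=H_\xi\circ s_i\quad\mbox{on }D_i$$
with at most $\eta'|\Xi|$ exceptions. The corresponding identity for $s_i^{-1}$ holds on $s_iD_i$, with as many exceptions. Since $\Gamma$ is free, these permutations define an action. Iterating the identities along the words of $\Sigma$ gives ii), if $\eta'$ is small enough.

To obtain i), take a finite quotient of $\Gamma$ in which no element of $\Sigma\setminus\{e\}$ is trivial. Replace $\Xi$ by its product with this quotient, with the diagonal action, and let $H$ depend only on the first coordinate. \fin

\subsection{Failure of the twisted inequality}

\noindent{\bf Proof of Theorem B.} Assume \eqref{Schur} with $q>4$. We keep the notation of Paragraph \ref{Free} and let $K=4L$. Call $\epsilon\in\{\pm1\}^K$ \emph{good} if there is a strictly increasing map $i:\mathcal I\to\{1,\dots,K\}$ with $\epsilon_{i(k)}=(-1)^k$. In a sequence of independent random signs, the expected time needed to find a given subsequence of length $L$ is $2L$. By Markov's inequality, at least half of the $\epsilon$ are good.

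For each good $\epsilon$, fix such a map and an increasing homeomorphism $\iota_\epsilon$ of $\R$ with
\begin{equation}\label{iota}
\begin{array}{ll}
\iota_\epsilon(\mathcal J_k)\subset\big(i(k),i(k)+1\big)&\mbox{for }k\in\mathcal I,\\[3pt]
\iota_\epsilon(\mathcal J_k)\cap[1,K+1]=\emptyset&\mbox{for }k\notin\mathcal I.
\end{array}
\end{equation}
Let $\Gamma$ be the free product of one copy of $\F$ for each good $\epsilon$. The copy indexed by $\epsilon$ acts on $\R$ by $t\mapsto\iota_\epsilon(g\cdot\iota_\epsilon^{-1}t)$. Let $\Sigma$ be the ball of radius $2mn$ in $\Gamma$. Let $D$ consist of $1,\dots,K+1$ and all the points $\iota_\epsilon(\nu(l,b_0))$. Apply Lemma \ref{L9}, with $\eta$ to be chosen, and write $\pi_\epsilon$ for the resulting permutation representation of the $\epsilon$-th copy of $\F$ on $\ell_2(\Xi)$.

Put $\Omega=\Xi\times\{0,1\}$ and define the block diagonal matrices
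$$V=\bigoplus\nolimits_\epsilon\pi_\epsilon(\mathbf V),\qquad Y=\bigoplus\nolimits_\epsilon\pi_\epsilon(\mathbf Y),$$
where $\pi_\epsilon$ is applied entrywise and the block is zero if $\epsilon$ is not good. They have $\mathcal N=2^K|\Omega|$ rows. By Lemma \ref{L9} i), the normalized trace of $\pi_\epsilon(g)$ equals $\tau(g)$ on words of length at most $2mn$. Hence each good block has exactly the moments estimated in Lemma \ref{L8}. Since $p_2\le2m$, this gives
\begin{equation}\label{Vnorm}
\|V\|_{p_2}\lesssim\mathcal N^{1/p_2}n^{-\frac14}.
\end{equation}
Since $q>4$, H\"older's inequality gives $\operatorname{tr}(x^2)^{q/2-1}\le\operatorname{tr}(x)^{q/2-2}\operatorname{tr}(x^{q/2})$ for $x\ge0$ and the normalized trace. We apply it to the good blocks of $YY^*$ and obtain
\begin{equation}\label{Ynorm}
\|Y\|_q\gtrsim\mathcal N^{1/q}n^{\frac14-\frac1q}.
\end{equation}

We now choose the cuts. For $(\xi,\beta)\in\Omega$, and for the column $\kappa=(\xi',l,b_0)$ of a good block $\epsilon$, set
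$$t_i(\xi,\beta)=H_\xi(i),\qquad h(\kappa)=H_{\xi'}\big(\iota_\epsilon(\nu(l,b_0))\big).$$
On the zero blocks $h$ is arbitrary. Suppose that $\xi$ is not exceptional in Lemma \ref{L9} ii). In a row labeled by $\xi$, the term $(k,b)$ of \eqref{expand} lies in a column with $\xi'=g_b^{-1}\xi$. For that column,
$$h(\kappa)=H_\xi\big(\iota_\epsilon(g_b\cdot\nu(l,b_0))\big).$$
As $H_\xi$ is strictly increasing, \eqref{orbit} and \eqref{iota} show that $\mathcal T$ multiplies this term by $\epsilon_{i(k)}=(-1)^k$ if $k\in\mathcal I$, and by $0$ otherwise. Thus $\mathcal TV$ and $Y$ agree outside at most $\eta\mathcal N$ rows. By \eqref{expand}, the operator norm of $Y$ is at most a constant $C_n$ independent of $\eta$. Deleting rows does not increase Schatten norms, so
$$\|\mathcal TV\|_q\ge\|Y\|_q-C_n(\eta\mathcal N)^{1/q}.$$
Choose $\eta$ so small that the last term is at most half of the lower bound in \eqref{Ynorm}. Lemma \ref{L6} and \eqref{Vnorm} then give
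$$\mathcal N^{1/q}n^{\frac14-\frac1q}\,\lesssim\,\sqrt K\,\mathcal N^{1/p_1+1/p_2}n^{-\frac14}\,\lesssim\,\mathcal N^{1/q}.$$
This is false for large $n$. \fin

\noindent{\bf Proof of Corollary C.} Part b) was established in the proof of Theorem A. The inequality in a) is the dual form of \eqref{Schur}. In the local $L_2$ range it follows from Lemma \ref{L5} and Theorem A with $d=1$ and $u_1=-u_2=1$, after letting $r\to0$ and $R\to\infty$ on Schwartz functions. Its failure for $\min_jp_j<4/3$ is what we have just proved. \fin

\begin{remark}
\emph{The matrices above come from Ramsey's theorem, so the proof gives no useful rate of growth in terms of their size. It gives no growth at all when $q=4$. In the other direction, Lemma \ref{L4} loses a factor $\rho^\varepsilon$ at the vertices of the local $L_2$ triangle and says nothing beyond it. Neither argument reaches the triples with $4/3\le\min_jp_j\le2$.}
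\end{remark}

\begin{thebibliography}{99}

\bibitem{AU} A. Amenta and G. Uraltsev, The bilinear Hilbert transform in UMD spaces. Math. Ann. \textbf{378} (2020).

\bibitem{CT} A. Culiuc and S. Treil, The Carleson embedding theorem with matrix weights. Int. Math. Res. Not. (2019).

\bibitem{DT} C. Demeter and C. Thiele, On the two-dimensional bilinear Hilbert transform. Amer. J. Math. \textbf{132} (2010).

\bibitem{DLMV1} F. Di Plinio, K. Li, H. Martikainen and E. Vuorinen, Multilinear singular integrals on non-commutative $L^p$ spaces. Math. Ann. \textbf{378} (2020).

\bibitem{DLMV2} F. Di Plinio, K. Li, H. Martikainen and E. Vuorinen, Banach-valued multilinear singular integrals with modulation invariance. Int. Math. Res. Not. (2022).

\bibitem{DKST} P. Durcik, V. Kova\v{c}, K.A. \v{S}kreb and C. Thiele, Norm variation of ergodic averages with respect to two commuting transformations. Ergodic Theory Dynam. Systems \textbf{39} (2019).

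\bibitem{Fef} C. Fefferman, The multiplier problem for the ball. Ann. of Math. \textbf{94} (1971).

\bibitem{GL} L. Grafakos and X. Li, Uniform bounds for the bilinear Hilbert transforms I. Ann. of Math. \textbf{159} (2004).

\bibitem{HLP} T. Hyt\"onen, M. Lacey and I. Parissis, The vector valued quartile operator. Collect. Math. \textbf{64} (2013).

\bibitem{Ka} V. Kargin, The norm of products of free random variables. Probab. Theory Related Fields \textbf{139} (2007).

\bibitem{KTZ} V. Kova\v{c}, C. Thiele and P. Zorin-Kranich, Dyadic triangular Hilbert transform of two general functions and one not too general function. Forum Math. Sigma \textbf{3} (2015).

\bibitem{LT1} M. Lacey and C. Thiele, $L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$. Ann. of Math. \textbf{146} (1997).

\bibitem{LT2} M. Lacey and C. Thiele, On Calder\'on's conjecture. Ann. of Math. \textbf{149} (1999).

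\bibitem{Mo} J.T. Moore, Amenability and Ramsey theory. Fund. Math. \textbf{220} (2013).

\bibitem{OAI} OpenAI, preprint on the scalar triangular Hilbert transform at the symmetric point (2026). Cited from memory, for attribution only.

\bibitem{PR} J. Parcet and K.M. Rogers, Twisted Hilbert transforms vs Kakeya sets of directions. J. Reine Angew. Math. \textbf{710} (2016).

\bibitem{PST} J. Parcet, M. de la Salle and E. Tablate, The local geometry of idempotent Schur multipliers. arXiv:2312.02895.

\bibitem{Pe} V. Pestov, On free actions, minimal flows, and a problem by Ellis. Trans. Amer. Math. Soc. \textbf{350} (1998).

\bibitem{PSS} D. Potapov, A. Skripka and F. Sukochev, Spectral shift function of higher order. Invent. Math. \textbf{193} (2013).

\end{thebibliography}

\end{document}
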